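\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem*{corol}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{que}[theorem]{Question}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\oG}{\overline{\Gamma}}

\begin{document}

\title{The Triviality Problem for finitely presented amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a finite presentation of an amenable group defines the trivial group. Within the same class, finiteness, solvability, elementary amenability, residual finiteness and simplicity are also undecidable. Moreover, we construct an infinite finitely presented amenable group all of whose non-trivial quotients have unsolvable Word Problem. The groups are central extensions of groups of piecewise translations of self-simulating tilings of the plane.
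\end{abstract}

\maketitle

\section{Introduction}

This paper concerns decision problems for finite presentations that are known in advance to define amenable groups. Recall that a group generated by a finite set $\Sigma$ is \emph{amenable} if for every $\varepsilon>0$ it has a non-empty finite subset $F$ with $|sF\setminus F|\le\varepsilon|F|$ for all $s\in\Sigma$.

Adian \cite{Adi} and Rabin \cite{Rab} proved that triviality cannot be decided from a finite presentation. Miller \cite{Mil} found a non-trivial finitely presented group all of whose non-trivial quotients have unsolvable Word Problem (WP). These constructions use free products and HNN extensions, and the non-trivial groups they produce contain non-abelian free subgroups.

Amenability does not make the WP solvable, as Kharlampovich's solvable groups show \cite{Kha}. For the Triviality Problem, however, the classical amenable groups behave well. A finitely generated simple elementary amenable group is finite \cite{Chou}. Hence every non-trivial finitely generated elementary amenable group has a non-trivial finite quotient. Searching in parallel for such a quotient and for a proof of triviality therefore decides triviality in this class.

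An infinite finitely presented simple amenable group was constructed only recently, by OpenAI \cite{OAI}. It has no non-trivial finite quotient, but it has solvable WP, so it can simply be added to the list of quotients in the search. To our knowledge the following remained open.

\begin{question}
Is there an algorithm that decides, given a finite presentation of an amenable group, whether the group is trivial? Does every non-trivial finitely presented amenable group have a non-trivial quotient with solvable WP?
\end{question}

We answer both parts in the negative.

\begin{theo}\label{A}
There is an algorithm that, given a Turing machine $M$, outputs a finite presentation of an amenable group $\Gamma_M$ with the following properties.
\begin{itemize}
\item[(i)] If $M$ halts, then $\Gamma_M$ is trivial.
\item[(ii)] If $M$ does not halt, then $\Gamma_M$ is non-trivial and all its non-trivial quotients have unsolvable WP.
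\end{itemize}
\end{theo}

\begin{corol}
Let $\mathsf P$ be a property of groups that holds for some finitely presented amenable group and that, for finitely presented groups, implies solvability of the WP. Then no algorithm decides $\mathsf P$ on the finite presentations of amenable groups. This applies to being trivial, finite, abelian, nilpotent, residually finite or simple. Being solvable and being elementary amenable are undecidable on these presentations as well.
\end{corol}

Indeed, if $H$ is a finitely presented amenable group with $\mathsf P$, then $H\times\Gamma_M$ has $\mathsf P$ exactly when $M$ halts. For the last sentence, note that in case (ii) the group $\Gamma_M$ has no non-trivial finite quotient, so it is not elementary amenable.

Theorem \ref{A} is a special case of a more precise statement. A set $\mathcal P\subset\{0,1\}^{\N}$ is \emph{effectively closed} if some program lists binary words so that $\mathcal P$ consists of the sequences having no listed prefix.

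\begin{theo}\label{B}
There is an algorithm that, given a program for an effectively closed set $\mathcal P$, outputs a finite presentation of a perfect amenable group $\Gamma$. This group is trivial if and only if $\mathcal P=\emptyset$. The WP of every non-trivial quotient of $\Gamma$ computes an element of $\mathcal P$.
\end{theo}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Theorem \ref{B} is proved in Section \ref{group}. For Theorem \ref{A}, fix a non-empty effectively closed set with no computable element (see \cite{JS}). Run its program, and list in addition the empty word if $M$ halts.
\end{proof}

Our groups belong to the circle of topological full groups. Such groups are amenable for minimal $\Z$-actions \cite{JM}, but not in general for $\Z^2$-actions \cite{EM}. Slow growth of the complexity was used by Matte Bon \cite{MB} in the case of $\Z$. Local $3$-cycles were used as generators by Grigorchuk and Medynets \cite{GM} and by Nekrashevych \cite{Nek}.

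The closest predecessor is \cite{OAI}, from which we borrow two ideas. The first is to generate the group by conditional permutations of tracks and by translations with zero sum, and to show that finitely many relations define a central extension. The second is to hide the displacement of a mean field by adding correlated noise. The arguments of \cite{OAI} are carried out for a specific arithmetic system of polygons. We need versions that apply to tilings performing arbitrary computations, and we prove them here; no theorem of \cite{OAI} is used.

The tilings come from the fixed-point construction of Durand, Romashchenko and Shen \cite{DRS}. The structure found in Section \ref{controls} is a partial Boolean algebra in the sense of Kochen and Specker \cite{KS}. We also recall that, for algebras attached to subshifts, deducing distant commutation relations from local ones has been studied under the name \emph{quantum rigidity}. We have not been able to check a reference for this, and we use no result of that kind.

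\medskip
The sections have the following contents.
\begin{itemize}
\item[Section \ref{prel}] We attach a finite presentation $\Gamma(\tau)$ to every tile set $\tau$.
\item[Section \ref{amen}] We prove amenability of groups of piecewise translations of a subshift with $O(n^2\sqrt{\log n})$ patterns of size $n$.
\item[Section \ref{controls}] We study conditional permutations inside the abstract group, and show that pairwise compatible conditions are jointly compatible (Proposition \ref{joint}).
\item[Section \ref{tiles}] We construct the tile sets and show that all the conditions they define are compatible (Proposition \ref{rigid}).
\item[Section \ref{group}] We identify $\Gamma(\tau)$ up to a central subgroup and prove Theorem \ref{B}.
\item[Section \ref{final}] We give two further consequences and some open questions.
\end{itemize}

\section{Preliminaries}\label{prel}

We write $[k]=\{1,\dots,k\}$ and $[a,b]=aba^{-1}b^{-1}$. The sup norm on $\Z^2$ is $|\cdot|$, and $Q_n=\{v\in\Z^2:|v|\le n\}$.

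A \emph{tile set} $\tau$ is a finite set of unit squares with coloured sides. A tile is determined by its four colours. The space $X=X(\tau)\subset\tau^{\Z^2}$ consists of the tilings in which adjacent sides match. The group $\Z^2$ acts on it by $(g\cdot x)(v)=x(v-g)$. We denote by $p_X(n)$ the number of restrictions of elements of $X$ to $Q_n$.

Put $m=50$ and $\Omega=X\times[m]$. The elements of $[m]$ are called \emph{tracks}. Let
$$\Lambda=\Big\{\lambda\in(\Z^2)^m:\ \sum_i\lambda_i=0\Big\},\qquad W=\Lambda\rtimes\Alt(m),\qquad A=\Alt([49])\le W .$$
The group $W$ is finitely presented and perfect, and it is the normal closure of $A$. For $g\in\Z^2$ put $d(g)=(g,\dots,g,-49g)\in\Lambda$. This element commutes with $A$.

For $I\subset[49]$, let $W_I$ consist of the elements of $W$ whose permutation part fixes $I$ pointwise and whose translation part vanishes on $I$. For $|I|\le5$, including $I=\emptyset$, the group $W_I$ is generated by finitely many elements each involving at most three tracks.

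\begin{definition}\label{pres}
The group $\Gamma=\Gamma(\tau)$ is the quotient of the free product of $W$ and the finite group $A^\tau$ by the following relations.
\begin{itemize}
\item[(R1)] The constant functions in $A^\tau$ are identified with $A\le W$.
\item[(R2)] For each $I\subset[49]$ with $|I|=5$, the group $W_I$ commutes with $\Alt(I)^\tau$.
\item[(R3)] For $e\in\{(1,0),(0,1)\}$, each colour $\kappa$ and each $\sigma\in A$, we have $k^+=d(e)k^-d(e)^{-1}$. Here $k^\pm\in A^\tau$ equals $\sigma$ on the tiles whose side in direction $\pm e$ has colour $\kappa$, and equals $1$ on the other tiles.
\end{itemize}
\end{definition}

This is a finite presentation, computable from $\tau$. The group $\Gamma$ is perfect and is the normal closure of $A$. It acts on $\Omega$: the group $\Alt(m)$ permutes the tracks, and
$$\lambda(x,i)=(\lambda_i\cdot x,i),\qquad k(x,i)=\big(x,k(x(0))(i)\big)\qquad(\lambda\in\Lambda,\ k\in A^\tau).$$
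Let $G(\tau)$ be the image of $\Gamma$ under this action.

Put $\oG=\Gamma/Z(\Gamma)$. Since $\Gamma$ is perfect, $\oG$ has trivial centre by Gr\"un's lemma. For $I\subset[49]$ with $|I|\ge5$, let $\Gamma_I\le\oG$ be generated by the images of the groups $d(g)\Alt(I)^\tau d(g)^{-1}$, $g\in\Z^2$.

\begin{lemma}\label{tracks}
\begin{itemize}
\item[(i)] $W_I$ centralizes $\Gamma_I$.
\item[(ii)] If $I\cap J=\emptyset$, then $\Gamma_I$ and $\Gamma_J$ commute.
\item[(iii)] An element lying in $\Gamma_I$ for every $I$ with $|I|=5$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $|I|=|J|=5$. Part (i) follows from (R2), because $d(g)$ normalizes $W_I$.

For (ii), given $g,h\in\Z^2$, choose $\lambda\in\Lambda$ equal to $g$ on $I$ and to $h$ on $J$. By (R2), $\lambda$ conjugates $\Alt(I)^\tau$ as $d(g)$ does, and $\Alt(J)^\tau$ as $d(h)$ does. These two subgroups of $A^\tau$ commute.

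For (iii), $\oG$ is generated by elements of $W$ and of $A^\tau$ involving at most three tracks. By (i) and (ii), the given element commutes with each of them. So it is central, hence trivial.
\end{proof}

\section{Complexity and amenability}\label{amen}

\begin{theorem}\label{amenable}
Let $X$ be a non-empty $\Z^2$-subshift on which the action is free, and suppose that $p_X(n)=O(n^2\sqrt{\log n})$. Let $G$ be a finitely generated group of bijections of $X\times[m]$ of the form
$$g(x,i)=\big(c_g(x,i)\cdot x,\ j_g(x,i)\big),$$
with $c_g$ and $j_g$ locally constant. Then $G$ is amenable.
\end{theorem}

Fix a finite symmetric generating set $\Sigma$. Choose $r\ge1$ such that, for all $s\in\Sigma$, we have $|c_s|\le r$ and the functions $c_s,j_s$ depend only on $i$ and $x|_{Q_r}$. Let $N$ be large. Implicit constants do not depend on $N$, and limits are taken as $N\to\infty$.

For each pattern $P$ on $Q_{3N}$ occurring in $X$, choose $x_P\in X$ extending it. Let $Y$ be the set of \emph{sites} $y=(P,z,i)$, with $z\in\Z^2$ and $i\in[m]$. Put $\pr(y)=(z\cdot x_P,i)$. By freeness, the formula
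$$gy=\big(P,\ z+c_g(\pr y),\ j_g(\pr y)\big)$$
defines an action of $G$ on $Y$, and $\pr$ is equivariant. Thus $G$ acts orthogonally on the real space $\ell^2(Y)$.

Fix a smooth function $\psi\colon\R^2\to[0,1]$ that equals $1$ on $[-1,1]^2$ and vanishes outside $(-2,2)^2$. Put
$$a=\frac{\log N}{N},\qquad u(P,z,i)=a\,\psi(z/N).$$

\begin{lemma}\label{cov}
There is a positive semidefinite matrix $B$, supported on the sites with $N<|z|<2N$, such that $C=1+B$ satisfies, for all $s\in\Sigma$,
$$\|C^{-1/2}(su-u)\|\to0,\qquad \|C^{-1/2}(sCs^{-1}-C)C^{-1/2}\|_{\HS}\to0 .$$
\end{lemma}

\begin{proof}
Put $w(P,z,i)=\exp(-(|z_1|+|z_2|)/N)$. Let $V_k\subset\ell^2(Y)$ consist of the functions $w\cdot(f\circ\pr)$, where $f(x,i)$ depends only on $i$ and $x|_{Q_k}$. These spaces increase with $k$, and $\dim V_k\le m\,p_X(k)$. Let $E_k$ be the orthogonal projection onto $V_k$, and put $V_{-1}=0$. Set
$$R=\lfloor N^{1/10}\rfloor,\qquad\beta=(\log N)^4,\qquad\delta=\frac{\log\beta}{\log(R/r)} .$$
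Define $\theta_k$ by $1+\theta_k=\beta(k/r)^{-\delta}$ for $r\le k\le R$. Put $\theta_k=\beta-1$ for $k<r$, and $\theta_k=0$ for $k>R$. The operator
$$\Theta=\sum_{k=r}^{R-1}(\theta_k-\theta_{k+1})E_k$$
acts on $V_k\ominus V_{k-1}$ as the scalar $\theta_k$.

For $j=1,2$, let $D_j$ be multiplication by $(\partial_j\psi)(z/N)/w$. Then $\|D_j\|=O(1)$ and $\|sD_js^{-1}-D_j\|=O(1/N)$. Define
$$B=D_1\Theta D_1+D_2\Theta D_2 .$$
Since $D_j(1+\Theta)D_j\le\|D_j\|^2+B$, we have
\begin{equation}\label{bounded}
\|(1+\Theta)^{1/2}D_jC^{-1/2}\|=O(1).
\end{equation}

\emph{The mean.} By Taylor's formula, $su-u=D_1v_1+D_2v_2+\eta$. Here $v_j=(a/N)\,w\cdot(c\circ\pr)\in V_r$, where $c$ is the $j$th coordinate of $c_{s^{-1}}$. The remainder $\eta$ is $O(a/N^2)$, and it is supported on $O(N^2p_X(3N))$ sites. Hence $\|\eta\|\to0$, and
$$\|v_j\|^2=O\big(a^2p_X(3N)\big)=O\big((\log N)^{5/2}\big).$$
Since $1+\Theta$ equals $\beta$ on $V_r$, the adjoint of \eqref{bounded} gives $\|C^{-1/2}D_jv_j\|=O(\beta^{-1/2}\|v_j\|)\to0$.

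\emph{The covariance.} For $k\ge r$, let $V_k'$ consist of the functions $w\cdot(f\circ s^{-1}\circ\pr)$, with $f$ as in the definition of $V_k$. Then $V_{k-r}\subset V_k'\subset V_{k+r}$. The space $sV_k$ is obtained from $V_k'$ by multiplying by $sw/w=1+O(1/N)$. So the projection $E_k'$ onto $V_k'$ satisfies $\|sE_ks^{-1}-E_k'\|=O(1/N)$.

Define $\Theta'$ and $B'$ as above, with $E_k'$ in place of $E_k$. The operator $sBs^{-1}-B'$ has norm $O(\beta/N)$ and rank $O(p_X(R))$. Its Hilbert--Schmidt norm therefore tends to $0$. By \eqref{bounded}, it remains to prove that
$$\|H(\Theta'-\Theta)H\|_{\HS}\to0,\qquad\text{where } H=(1+\Theta)^{-1/2}.$$

Let $\Theta_\pm=\sum_{k=r}^{R-1}(\theta_k-\theta_{k+1})E_{k\pm r}$ and $\Delta=\Theta_+-\Theta_-$. Both $\Theta$ and $\Theta'$ lie between $\Theta_-$ and $\Theta_+$. Hence
$$-H\Delta H\le H(\Theta'-\Theta)H\le H\Delta H .$$
Comparing diagonal entries in an eigenbasis of the middle operator, we see that its Hilbert--Schmidt norm is at most that of $H\Delta H$.

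On $V_k\ominus V_{k-1}$, the operator $H\Delta H$ is the scalar $(\theta_{k-r}-\theta_{k+r})/(1+\theta_k)$. This is $O(\delta/(k+1))$, and it vanishes for $k>R+r$. Summing over dyadic ranges of $k$, we get
$$\|H\Delta H\|_{\HS}^2=O\Big(\delta^2\sum_{1\le2^j\le4R}4^{-j}p_X(2^j)\Big)=O\Big(\frac{(\log\beta)^2}{\sqrt{\log R}}\Big)\to0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{amenable}]
Let $\gamma$ be the standard Gaussian product measure on $\R^Y$. Let $\Psi\in L^2(\gamma)$ be the square root of the density of the Gaussian measure with mean $2u$ and covariance $C$. It is a unit vector, and it depends only on the finitely many coordinates with $|z|<2N$.

The Gaussian measure with mean $2su$ and covariance $sCs^{-1}$ has relative entropy
$$\tfrac12\big(\operatorname{tr}K-\log\det(1+K)\big)+2\|C^{-1/2}(su-u)\|^2$$
with respect to the previous one, where $K=C^{-1/2}(sCs^{-1}-C)C^{-1/2}$. This tends to $0$ by Lemma \ref{cov}. Hence $\langle s\Psi,\Psi\rangle\to1$ for all $s\in\Sigma$.

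A \emph{configuration} is a finitely supported function $\xi\colon Y\to\{0,1,2,\dots\}$. We regard it as a finite collection of particles. The products of normalized Hermite polynomials form an orthonormal basis of $L^2(\gamma)$ indexed by the configurations. The group $G$ permutes this basis as it permutes the configurations. So we may view $\Psi$ as a unit $\ell^2$-function on configurations. It is supported on those having all particles in the region $|z|<2N$.

Each coordinate $t$ with $|z|\le N$ enters $\Psi$ only through a factor $\exp(at-a^2)$. The Hermite coefficients of this factor are $e^{-a^2/2}a^k/\sqrt{k!}$. Thus, under the probability distribution $|\Psi|^2$, the numbers of particles at these sites are independent Poisson variables of mean $a^2$.

Call a configuration \emph{full} if, for every $(x,i)\in X\times[m]$, it has a particle at some site $(P,z,i)$ such that $|z|\le N$ and $x$ agrees with $z\cdot x_P$ on $Q_{3N}+z$. For a given $(x,i)$ there is one such site for each $z\in Q_N$. This set of sites depends only on $i$ and $x|_{Q_{4N}}$. So the probability of not being full is at most
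$$m\,p_X(4N)\exp\big(-4(\log N)^2\big)\to0 .$$

Let $\mu$ be the uniform measure on $\Sigma$, and let $\varepsilon>0$. Take $N$ large and truncate $\Psi$. We obtain a finite set $Z$ of full configurations, all with particles in $|z|<2N$, such that the Markov operator of $\mu$ restricted to $Z$ has an eigenvalue at least $1-\varepsilon$. By the Perron--Frobenius theorem, a random word of length $n$ keeps some $\xi\in Z$ inside $Z$, at all of its $n$ steps, with probability at least $(1-\varepsilon)^n/|Z|$.

Consider such a word and a point $(x,i)$. Since $\xi$ is full, there is a particle matching $(x,i)$. The particle stays in $|z|<2N$, and $r\le N$. By induction on the number of steps, the point makes the same moves as the particle. In particular, its displacement never exceeds $3N$.

It follows that the word represents an element $g$ with $|c_g|\le3N$, for which $c_g$ and $j_g$ depend only on $i$ and $x|_{Q_{4N}}$. These elements form a finite set $F$, independent of $n$, and
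$$\mu^{*n}(F)\ge(1-\varepsilon)^n/|Z|\qquad\text{for all }n.$$
So the spectral radius of $\mu$ on $\ell^2(G)$ is at least $1-\varepsilon$. As $\varepsilon$ is arbitrary, Kesten's criterion \cite{Kes} shows that $G$ is amenable.
\end{proof}

\section{Controls}\label{controls}

In this section $\tau$ is arbitrary. Let $\iota\colon A\to\oG$ be the natural map. The following notion is an abstract version of ``permute the tracks over the set $U\subset X$''.

\begin{definition}
A \emph{control} is a homomorphism $p\colon A\to\oG$ such that
$$\iota(\sigma)p(\rho)\iota(\sigma)^{-1}=p(\sigma\rho\sigma^{-1})\quad(\sigma,\rho\in A),\qquad p(\Alt(I))\subset\Gamma_I\quad(|I|\ge5).$$
Two controls are \emph{orthogonal}, written $p\perp q$, if their images commute.
\end{definition}

The trivial homomorphism $0$ and the map $\iota$ are controls. If $p$ is a control, then so is $p'(\sigma)=\iota(\sigma)p(\sigma)^{-1}$, and we have $p\perp p'$ and $p''=p$. If $p\perp q$, then the pointwise product $p+q$ is a control. The conjugate of a control by $d(g)$ is a control.

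We write $p\le q$ if $p\perp q'$. Note that $p\le p+q$ whenever $p\perp q$. Since $A$ is perfect, $p\perp p$ implies $p=0$.

\begin{lemma}\label{order}
If $p\le s$ and $q\perp s$, then $p\perp q$. The relation $\le$ is a partial order.
\end{lemma}

\begin{proof}
Let $|I|=|J|=5$, and choose $\sigma\in A$ with $\sigma(I)\cap J=\emptyset$. The element $s(\sigma)=\iota(\sigma)s'(\sigma)^{-1}$ centralizes $q(\Alt(J))$. It conjugates $p(\Alt(I))$ to $p(\Alt(\sigma I))$, which commutes with $q(\Alt(J))$ by Lemma \ref{tracks}. So $p(\Alt(I))$ commutes with $q(\Alt(J))$. Thus $p\perp q$.

Transitivity follows at once. Suppose that $p\le q\le p$, and put $s=(p+q')'$. Then $s\perp p$ and $s\le q\le p$. Hence $s\perp s$, so $s=0$ and $p=q$.
\end{proof}

A \emph{partition} is a finite family $p_1,\dots,p_k$ of pairwise orthogonal controls with sum $\iota$. It defines a homomorphism $A^k\to\oG$, and its partial sums form a Boolean algebra. If every $p_j$ lies below $q$ or below $q'$, then $q$ is a partial sum, by antisymmetry.

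A set of controls is \emph{compatible} if each of its finite subsets consists of partial sums of a single partition. Orthogonal controls are compatible. By Lemma \ref{order}, the meet $p\wedge q$ of two partial sums is their greatest lower bound among all controls. Therefore the Boolean operations do not depend on the chosen partition, and a compatible set generates a well-defined Boolean algebra of controls. For compatible $p,q$ we have
\begin{equation}\label{meet}
(p\wedge q)([\sigma,\rho])=[p(\sigma),q(\rho)] .
\end{equation}

\begin{proposition}\label{joint}
A set of pairwise compatible controls is compatible.
\end{proposition}

\begin{proof}
By induction, suppose that $\{q_1,\dots,q_k\}$ is compatible and that $p$ is compatible with each $q_j$. Let $s$ be an atom of the Boolean algebra generated by the $q_j$. It suffices to write $s=s_1+s_2$ with $s_1\le p$ and $s_2\le p'$.

\emph{Step 1: for all $\rho\in A$, the group $s(\rho)p(A)s(\rho)^{-1}$ commutes with $p'(A)$.}

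Let $|I|=|J|=5$ and $\sigma\in\Alt(I)$. Put $x=s(\rho)p(\sigma)s(\rho)^{-1}$. By Lemma \ref{tracks}, $x$ depends on $\rho$ only through $\rho|_I$. So we may assume that $\rho\in\Alt(I_1)$, where $I\subset I_1$ and $|I_1|=12$.

Choose disjoint $12$-element sets $I_2,I_3\subset[49]\setminus(I_1\cup J)$. Choose $\alpha\in A$ of order three, supported on $I_1\cup I_2\cup I_3$, with $\alpha I_1=I_2$ and $\alpha I_2=I_3$. Let $L\cong\Alt(12)$ be the corresponding diagonal subgroup of $\Alt(I_1)\times\Alt(I_2)\times\Alt(I_3)$. It centralizes $\alpha$.

Since $p$ is compatible with $q_j$, the element $p(\alpha)$ commutes with $q_j(L)$ and with $q_j'(L)$. As $L$ is perfect, \eqref{meet} shows that $s(L)$ lies in the group generated by these subgroups. Hence $p(\alpha)$ commutes with $s(L)$.

Let $\hat\rho\in L$ extend $\rho$. Then $x=s(\hat\rho)p(\sigma)s(\hat\rho)^{-1}$, and so
$$p(\alpha)\,x\,p(\alpha)^{-1}=s(\hat\rho)\,p(\alpha\sigma\alpha^{-1})\,s(\hat\rho)^{-1}\in\Gamma_{I_2}.$$
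This element commutes with $p'(\Alt(J))$, and so does $p(\alpha)$. Therefore $x$ commutes with $p'(\Alt(J))$, which proves Step 1.

\emph{Step 2: splitting $s$.}

Let $M_1$ and $M_2$ be generated by the $s(A)$-conjugates of $p(A)$ and of $p'(A)$, respectively. Both are normalized by $s(A)$ and by $\iota(A)$. They commute by Step 1. Since $\iota(A)\subset M_1M_2$, we have
$$s(A)=[s(A),\iota(A)]\subset M_1M_2 .$$
Thus $\{(\sigma,x_1,x_2)\in A\times M_1\times M_2:\ s(\sigma)=x_1x_2\}$ is a central extension of $A$.

Let $\tilde A$ be the universal central extension of $A$, and regard $s$, $p$ and $\iota$ as defined on $\tilde A$. We obtain unique homomorphisms $s_j\colon\tilde A\to M_j$ with $s=s_1s_2$ pointwise. By uniqueness, $\iota(\rho)s_j(\sigma)\iota(\rho)^{-1}=s_j(\rho\sigma\rho^{-1})$. Since $M_1$ and $M_2$ commute, it follows that
$$s_1([\sigma,\rho])=[s_1(\sigma),\iota(\rho)]=[s(\sigma),p(\rho)] .$$

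For $|I|\ge5$, the preimage of $\Alt(I)$ in $\tilde A$ is perfect \cite{Sch}. By the last formula, $s_1$ maps it into $\Gamma_I$. In particular, $s_1$ maps the kernel of $\tilde A\to A$ into every $\Gamma_I$. By Lemma \ref{tracks}(iii), it kills this kernel. So $s_1$ is a control, and so is $s_2$ by symmetry. Finally, $s_1\perp s_2$, $s_1\perp p'$ and $s_2\perp p$, because $M_1$ and $M_2$ commute.
\end{proof}

\section{The tile sets}\label{tiles}

Fix a program $e$ for an effectively closed set $\mathcal P$. Call a binary word $\omega$ \emph{admissible} if $e$ lists no prefix of $\omega$ within $|\omega|$ steps. Prefixes of admissible words are admissible. A sequence belongs to $\mathcal P$ if and only if all its prefixes are admissible.

We use the construction with variable zoom factor of \cite{DRS}. We describe it in some detail, because we need very slow zoom factors and we need the wires to cross.

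Fix a one-tape universal machine $U$ with polynomial overhead, and view it as a cellular automaton of radius one. Put
$$N_k=\lfloor k^{1/20}\rfloor,\qquad r_k=\lfloor\log_2N_k\rfloor .$$
A \emph{colour of level $k$} is a tuple $(i,j,\omega,b)$. Here $i,j\in\Z/N_k\Z$, the word $\omega$ is admissible of length $r_k$, and $b$ belongs to a fixed finite alphabet containing a blank. Such colours are encoded by strings of $s_k=O(\log k)$ bits.

In a tile of $\tau_k$, all four sides carry the same $\omega$. The left and bottom sides carry $(i,j)$, the right side carries $(i+1,j)$, and the top side carries $(i,j+1)$. So every tiling splits uniquely into $N_k\times N_k$ \emph{blocks}. The allowed values of $b$ depend on $(i,j,\omega)$, and they implement the following layout of a block.

\begin{itemize}
\item \emph{Wires.} At the middle of each side, $s_{k+1}$ wires enter through consecutive edges. Each carries one bit. Within distance $20$ of the boundary the wires run straight, and the block contains nothing else. The $4s_{k+1}$ wires are then gathered into one bundle. The bundle turns a corner in such a way that \emph{every two wires cross in some cell}, and it ends at the bottom of the computation zone.
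\item \emph{Computation zone.} This is a square of side $\lfloor N_k/10\rfloor$ holding a space-time diagram of $U$. A horizontal edge carries the state of one cell of the automaton. A vertical edge carries the two states found on the bottom edges of its two adjacent cells. The first row contains a program $\Pi$, the number $k+1$, the word $\omega$, and the bits delivered by the wires. In the last row, the head must be in the accepting state.
\item All other edges are blank.
\end{itemize}

Given $\Pi$ and $k$, membership in $\tau_k$ can be decided in time polynomial in $|\Pi|$, $|e|$ and $\log k$. By the recursion theorem we can compute from $e$ a program $\Pi$ with the following behaviour. On input $k+1$, $\omega$ and four strings, it accepts if and only if the strings are the colours of a tile of $\tau_{k+1}$ whose word extends $\omega$.

The running time of $U$ on this program is bounded by a fixed polynomial in $|e|$ and $\log k$. So we can compute $k_0$ such that, for all $k\ge k_0$, we have $N_k\ge1000$, the layout fits in a block, and the computation finishes inside its zone. Put $\tau=\tau_{k_0}$.

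The construction has the following property for every $k\ge k_0$.
\begin{itemize}
\item[$(*)$] Given $\omega$ and the bits on the four sides of a block, the interior is filled in deterministically. Each new component of an edge colour is a prescribed function of components already found on the sides of one cell. The filling is legal if and only if the four strings form a tile of $\tau_{k+1}$ whose word extends $\omega$.
\end{itemize}

\begin{proposition}\label{classical}
The space $X=X(\tau)$ is non-empty if and only if $\mathcal P\ne\emptyset$, and every $x\in X$ computes an element of $\mathcal P$. The action of $\Z^2$ on $X$ is free, and $p_X(n)=O(n^2(\log n)^{1/4})$.
\end{proposition}

\begin{proof}
By $(*)$, a tiling by $\tau_k$ determines a tiling by $\tau_{k+1}$, effectively. The words of the successive levels are admissible, extend one another, and have lengths tending to infinity. So they define an element of $\mathcal P$.

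Put $L_k=N_{k_0}\cdots N_{k-1}$. By $(*)$, each tile of $\tau_k$ expands to a unique $L_k\times L_k$ patch of $\tau$-tiles. If $\mathcal P\neq\emptyset$, then every $\tau_k$ is non-empty, since it contains a blank corner tile. So $X\ne\emptyset$ by compactness.

A period of a tiling is divisible by every $L_k$, so the action is free.

Finally, let $k$ be minimal with $L_k\ge2n+1$. Then $L_k=O(nN_k)$ and $k=O(\log n)$. A pattern on $Q_n$ is determined by a $2\times2$ patch of $\tau_k$-tiles and by one of $L_k^2$ positions. There are $O(N_k^22^{r_k})=O(N_k^3)$ such patches. Hence $p_X(n)=O(n^2N_k^5)=O(n^2k^{1/4})$.
\end{proof}

We now repeat the passage from $\tau_k$ to $\tau_{k+1}$ with controls of $\Gamma(\tau)$ in place of truth values.

Let $c$ be a control. An \emph{observable on $c$} is a family of pairwise orthogonal controls with sum $c$, indexed by a finite set of values. Observables are \emph{compatible} if all their members are. A function of finitely many compatible observables is again an observable, defined by the Boolean operations. Two functions of one compatible family are compatible.

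A \emph{$\tau_k$-tiling on $c$} assigns to each edge of the square grid an observable on $c$, whose values are the colours of level $k$. We require that the four observables around each cell be compatible, and that the meet corresponding to any four colours not forming a tile of $\tau_k$ be $0$.

\begin{proposition}\label{rigid}
For every $k\ge k_0$ and every control $c$, all edge observables of a $\tau_k$-tiling on $c$ are compatible.
\end{proposition}

\begin{proof}
The $(i,j,\omega)$-components of two sides of a cell determine each other. By connectedness of the grid, the $(i,j,\omega)$-components of all edges are one and the same observable, up to relabelling its values. Each member of an edge observable lies below a member $c_0$ of this common observable. Controls below different members $c_0$ are orthogonal, hence compatible. So it suffices to work with the restriction of the tiling to one $c_0$. There $\omega$ and the division into blocks are fixed.

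The bit observable of a wire is the same all along the wire. Any two wires of a block cross, so their observables are compatible. By Proposition \ref{joint}, the $4s_{k+1}$ wire observables of a block are jointly compatible. Following the deterministic filling in $(*)$, we find that every edge observable of the block is a function of them.

If four strings are rejected by $\Pi$, their meet lies below the control of an illegal configuration of some cell, and hence is $0$. Therefore the strings on the sides of the blocks form a $\tau_{k+1}$-tiling on $c_0$.

Measure the distance between edges by the sup norm between their midpoints. Let $\mathsf R(d)$ be the statement that, for all $k\ge k_0$ and all $c$, any two edges at distance at most $d$ in a $\tau_k$-tiling on $c$ carry compatible observables.

We first check $\mathsf R(10)$. If the two edges belong to a common block, their observables are functions of its wires, and we are done. Otherwise both are within distance $10$ of the boundaries of their blocks. If one of them is not on a wire, its observable is constant on $c_0$. If both are on wires, then these wires pass through the same side of a block, so their observables are compatible.

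Next, $\mathsf R(d)$ implies $\mathsf R(2d)$ for $d\ge10$. Two edges at distance at most $2d$ lie in two blocks whose sides, as edges of the $\tau_{k+1}$-tiling, are at mutual distance at most $2d/N_k+3\le d$. By $\mathsf R(d)$ and Proposition \ref{joint}, the observables of these sides are jointly compatible. The two given observables are functions of them.

So $\mathsf R(d)$ holds for all $d$, and Proposition \ref{joint} completes the proof.
\end{proof}

\section{The presented group}\label{group}

Let $\tau$ be the tile set of Section \ref{tiles}, and let $\Gamma=\Gamma(\tau)$.

The factors of $A^\tau$ give an observable on $\iota$ with values in $\tau$. Attach its conjugate by $d(v)$ to the cell $v\in\Z^2$. By (R3), adjacent cells induce the same observable on their common side. We obtain a $\tau$-tiling on $\iota$. By Proposition \ref{rigid}, all the cell observables are compatible.

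By Stone duality, the Boolean algebra of clopen subsets of $X$ is generated by the sets $\{x:x(v)=t\}$, subject only to the following relations. For each $v$ these sets form a partition, and the sets given by mismatched adjacent tiles are disjoint. These relations hold for our controls. Hence there is a Boolean homomorphism $U\mapsto\varphi_U$ from clopen sets to controls, with
$$\varphi_X=\iota,\qquad d(g)\varphi_Ud(g)^{-1}=\varphi_{g\cdot U}.$$
It gives a homomorphism $\varphi\colon C(X,A)\to\oG$ on the group of locally constant functions $X\to A$. The image of $\varphi$ contains that of $A^\tau$.

\begin{proposition}\label{central}
If $X\neq\emptyset$, the kernel of $\Gamma\to G(\tau)$ is central.
\end{proposition}

\begin{proof}
A \emph{slot} over a non-empty clopen set $U$ is a map $e\colon U\to\Omega$ of the form $e(x)=(g\cdot x,i)$. We call $i$ its track and $g$ its offset. The offset is well defined because the action is free. Slots are \emph{disjoint} if their images are.

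Let $e_1,e_2,e_3$ be slots over $U$ on distinct tracks. Choose $w\in W$ with $w(x,j)=e_j(x)$ for $j=1,2,3$, and put
$$\langle e_1,e_2,e_3\rangle=w\,\varphi_U((1\,2\,3))\,w^{-1}\in\oG .$$
This does not depend on $w$. Indeed, a generator of $W_{\{1,2,3\}}$ involving at most three tracks lies in $W_I$ for some five-element set $I\supset\{1,2,3\}$, so Lemma \ref{tracks}(i) applies. The element is also unchanged if we reparametrize the triple, that is, replace $U$ by $g\cdot U$ and subtract $g$ from the three offsets. We associate with it the $3$-cycle $e_1(x)\mapsto e_2(x)\mapsto e_3(x)$, $x\in U$, of $\Omega$.

Call a family of triples using at most $20$ tracks \emph{aligned} if, after reparametrizing each triple, every track is used with only one offset. The elements of an aligned family lie in a single $W$-conjugate of $\varphi(C(X,A))$, and $C(X,A)$ acts faithfully on $\Omega$. This gives the following principle.
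\begin{itemize}
\item[$(\dagger)$] The elements of an aligned family satisfy all relations satisfied by the associated permutations of $\Omega$.
\end{itemize}
Two triples sharing at most one track are always aligned.

\emph{Step 1: $3$-cycles with repeated tracks.}

Let $e_1,\dots,e_k$, with $k\le5$, be pairwise disjoint slots over $U$. Their tracks may coincide. Choose slots $a,b$ over $U$ on two new tracks, and put $x_i=\langle a,b,e_i\rangle$. Clearly $x_i^3=1$. We claim that $(x_ix_j)^2=1$ for $i\neq j$.

If $e_i$ and $e_j$ are on different tracks, this follows from $(\dagger)$. Otherwise, choose slots $c,d$ over $U$ on two further tracks, and put $h=\langle e_j,c,d\rangle$. The triples of $h$ and $x_i$ share one track and have disjoint images, so $h$ commutes with $x_i$. Moreover, $hx_jh^{-1}=\langle a,b,c\rangle$ by $(\dagger)$. Conjugating by $h$ thus reduces the claim to the previous case.

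By Carmichael's presentation of the alternating group \cite[\S6.3]{CM}, the assignment $(a\,b\,e_i)\mapsto x_i$ extends to a homomorphism
$$\Alt(\{a,b,e_1,\dots,e_k\})\to\oG .$$
For $k=3$, let $t(e_1,e_2,e_3)$ be the image of the cycle $(e_1\,e_2\,e_3)$. It is a fixed word in $x_1,x_2,x_3$.

This element does not depend on $a,b$. To see this, let $a',b'$ be slots on two further tracks, and use the homomorphism for the list $e_1,e_2,e_3,a',b'$. By $(\dagger)$, it sends $(a'\,b'\,e_i)$ to $\langle a',b',e_i\rangle$. So the pairs $(a,b)$ and $(a',b')$ give the same element. Two arbitrary pairs can both be compared with a third one.

\emph{Step 2: subdivision.}

If $U=U_1\sqcup U_2$, then $t(e_1,e_2,e_3)$ is the product of the elements defined by the restrictions of the slots to $U_1$ and to $U_2$. Indeed, write $x_i=x_i^{(1)}x_i^{(2)}$ accordingly. It suffices to check that $x_i^{(1)}$ commutes with $x_j^{(2)}$ for all $i,j$.

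This follows from $(\dagger)$, unless $i\ne j$ and $e_i,e_j$ are on the same track. In that case, conjugate by the element $h$ of Step 1, with its slots restricted to $U_2$. This fixes $x_i^{(1)}$ and replaces $x_j^{(2)}$ by the restriction of $\langle a,b,c\rangle$ to $U_2$. Now $(\dagger)$ applies.

\emph{Step 3: conjugation.}

The group $\Gamma$ is generated by $W$ and by the elements of $A^\tau$ that equal a $3$-cycle $\sigma$ on one tile and $1$ on the others. Let $g$ be one of these generators. Subdivide $U$ so that each $ge_i$ is a slot. We claim that
$$g\,t(e_1,e_2,e_3)\,g^{-1}=t(ge_1,ge_2,ge_3).$$

For $g\in W$ this follows from the definitions. In the other case, $g$ is itself the element of a triple, on the three tracks moved by $\sigma$. Choose $a,b$ off these tracks. Then $g$, $\langle a,b,e_i\rangle$ and $\langle a,b,ge_i\rangle$ are aligned. So $(\dagger)$ gives $g\langle a,b,e_i\rangle g^{-1}=\langle a,b,ge_i\rangle$, and the claim follows.

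By Step 2 and induction on word length, the formula holds for every $g\in\Gamma$, after a sufficiently fine subdivision of $U$.

Suppose now that $g$ acts trivially on $\Omega$. Then its image in $\oG$ commutes with all the elements $t(e_1,e_2,e_3)$. These include all $W$-conjugates of the elements $\varphi_U((1\,2\,3))$, so they generate $\oG$. Since $\oG$ has trivial centre, $g\in Z(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The algorithm outputs the presentation of $\Gamma=\Gamma(\tau)$.

If $\mathcal P=\emptyset$, then $X=\emptyset$ by Proposition \ref{classical}. Hence $\iota=\varphi_X=\varphi_\emptyset=0$. Since $A$ normally generates $\Gamma$, the group $\oG$ is trivial. So $\Gamma$ is abelian and perfect, and therefore trivial.

If $\mathcal P\ne\emptyset$, then $X\neq\emptyset$, and $\Gamma$ acts non-trivially on $\Omega$. The group $G(\tau)$ is amenable by Proposition \ref{classical} and Theorem \ref{amenable}. By Proposition \ref{central}, $\Gamma$ is a central extension of $G(\tau)$, so it is amenable too.

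Finally, let $H$ be a non-trivial quotient of $\Gamma$. As $H$ is perfect, $\overline H=H/Z(H)$ is a non-trivial quotient of $\oG$. The WP of $\overline H$ is computable from that of $H$, by testing commutation with the generators.

Let $\mathcal J$ consist of the clopen sets $U$ such that $\varphi_U(A)$ is trivial in $\overline H$. It contains $\emptyset$ and is closed under finite unions. By \eqref{meet}, it is closed under passing to clopen subsets. It does not contain $X$, because $A$ normally generates $\overline H$.

Given a finite pattern with cylinder set $U$, formula \eqref{meet} lets us compute words for the elements of $\varphi_U(A)$. So the WP of $H$ decides whether $U\in\mathcal J$. We now assign tiles to the cells one at a time, always keeping the cylinder set outside $\mathcal J$. This is possible because $\mathcal J$ is closed under finite unions. We obtain a tiling $x\in X$ computable from the WP of $H$. By Proposition \ref{classical}, it computes an element of $\mathcal P$.
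\end{proof}

\section{Questions and final remarks}\label{final}

Let $n\ge5$. Novikov's proof that $S^n$ is unrecognizable (see \cite{CL}) effectively turns a finite presentation of a perfect group into a triangulated homology $n$-sphere, whose fundamental group is a central extension of the given group. This manifold is homeomorphic to $S^n$ exactly when the given group is trivial. Applying the construction to the groups $\Gamma_M$, we see that $S^n$ cannot be recognized even among homology spheres with amenable fundamental group.

Cavaleri \cite[Theorem B]{Cav} proved that a recursively presented amenable group has solvable WP if and only if its Equality Problem is solvable on a generic set of words. Hence, if $M$ does not halt, every non-trivial recursively presented quotient of $\Gamma_M$ has unsolvable generic Equality Problem.

The Corollary in the Introduction does not cover all Markov properties. An affirmative answer to the following question would give the full Adian--Rabin theorem within the class of amenable groups.

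\begin{que}
Given a finitely presented amenable group $H$, can one arrange in Theorem \ref{A} that $H$ embeds in $\Gamma_M$ whenever $M$ does not halt?
\end{que}

Our amenability proof gives no control on the growth of the groups, and we do not know the answer to the following.

\begin{que}
Is the Triviality Problem decidable for finite presentations of groups of subexponential growth?
\end{que}

\begin{thebibliography}{99}

\bibitem{Adi} S. I. Adian, \emph{Algorithmic unsolvability of problems of recognition of certain properties of groups}, Dokl. Akad. Nauk SSSR \textbf{103} (1955), 533--535.

\bibitem{Cav} M. Cavaleri, \emph{F\o lner functions and the generic Word Problem for finitely generated amenable groups}, J. Algebra \textbf{511} (2018), 388--404.

\bibitem{CL} A. V. Chernavsky and V. P. Leksine, \emph{Unrecognizability of manifolds}, Ann. Pure Appl. Logic \textbf{141} (2006), 325--335.

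\bibitem{Chou} C. Chou, \emph{Elementary amenable groups}, Illinois J. Math. \textbf{24} (1980), 396--407.

\bibitem{CM} H. S. M. Coxeter and W. O. J. Moser, \emph{Generators and relations for discrete groups}, 4th ed., Springer, 1980.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem{EM} G. Elek and N. Monod, \emph{On the topological full group of a minimal Cantor $\Z^2$-system}, Proc. Amer. Math. Soc. \textbf{141} (2013), 3549--3552.

\bibitem{GM} R. Grigorchuk and K. Medynets, \emph{Presentations of topological full groups by generators and relations}, J. Algebra \textbf{500} (2018), 46--68.

\bibitem{JS} C. G. Jockusch and R. I. Soare, \emph{$\Pi^0_1$ classes and degrees of theories}, Trans. Amer. Math. Soc. \textbf{173} (1972), 33--56.

\bibitem{JM} K. Juschenko and N. Monod, \emph{Cantor systems, piecewise translations and simple amenable groups}, Ann. of Math. \textbf{178} (2013), 775--787.

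\bibitem{Kes} H. Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. \textbf{7} (1959), 146--156.

\bibitem{Kha} O. Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 852--873.

\bibitem{KS} S. Kochen and E. P. Specker, \emph{The problem of hidden variables in quantum mechanics}, J. Math. Mech. \textbf{17} (1967), 59--87.

\bibitem{MB} N. Matte Bon, \emph{Subshifts with slow complexity and simple groups with the Liouville property}, Geom. Funct. Anal. \textbf{24} (2014), 1637--1659.

\bibitem{Mil} C. F. Miller III, \emph{The word problem in quotients of a group}, in: Aspects of Effective Algebra (J. N. Crossley, ed.), 1981, 246--250.

\bibitem{Nek} V. Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 707--732.

\bibitem{OAI} OpenAI, \emph{An infinite finitely presented simple amenable group}, preprint dated 23 September 2026, \texttt{github.com/openai/math}, result 253.

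\bibitem{Rab} M. O. Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of Math. \textbf{67} (1958), 172--194.

\bibitem{Sch} I. Schur, \emph{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. \textbf{139} (1911), 155--250.

\end{thebibliography}

\end{document}
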